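\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{kl}{Key Lemma}

\begin{document}

\title[Bergman kernels and isoperimetric comparison]{Variation of Bergman kernels and isoperimetric comparison on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We shall prove that a compact K\"ahler manifold with a lower Ricci curvature bound contains, for every volume, a region whose perimeter is at most that of the geodesic ball of equal volume in the complex space form. For positive Ricci curvature the proof uses variation of Bergman kernels, and the result extends the optimal volume bound of Fujita and Zhang to all scales.
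\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to deduce an isoperimetric theorem from the plurisubharmonic variation of Bergman kernels. Let $\{D_t\}$ be a family of domains with pseudoconvex total space. By a theorem of Berndtsson \cite{Bern06} (see \cite{MY04} for Riemann surfaces), the logarithm of the fibrewise Bergman kernel is plurisubharmonic. Xu Wang \cite{Wang14}, \cite{Wang17} gave variational formulas that display the contribution of the moving boundary. Berndtsson's theorem is a complex form of the Brunn--Minkowski inequality, so one expects it to compare volume with boundary area. The obstacle is that it concerns kernels and not volumes. The kernel is the reciprocal of the volume at the centre of a balanced domain, but a general K\"ahler manifold has no circle symmetry. Our starting point is to replace symmetry by a variational principle. We shall construct weights that concentrate on strongly pseudoconvex domains and whose Bergman measures at a given point are almost uniform. The first variation of the kernel then bounds the area of the boundary, with the constant of complex projective space. A second argument, using the torsion function, treats negative lower bounds. Together they give the K\"ahler counterpart of the comparison theorem of Morgan and Johnson \cite{MJ00}.

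\section{Basic notions and results}

Let $X$ be a compact connected complex manifold of dimension $n\geq2$, with K\"ahler form $\omega=i\sum g_{j\bar k}dz^j\wedge d\bar z^k$. Volumes and perimeters refer to the Riemannian metric $\omega(\cdot,J\cdot)$. For a real function $u$ put
\[
|\partial u|^2:=\sum g^{\bar kj}u_ju_{\bar k}=\tfrac12|\nabla u|^2,\qquad \Delta u:=\sum g^{\bar kj}u_{j\bar k}.
\]
Thus $2\Delta$ is the Laplace--Beltrami operator. We shall write the volume form as $\kappa_n\mu$, where
\[
\mu:=(\omega/2\pi)^n,\qquad \kappa_n:=(2\pi)^n/n!.
\]
The isoperimetric profile $I_X(v)$, $0<v<\Vol(X)$, is the least perimeter of a subset of $X$ of volume $v$.

For $c\in\R$, the simply connected complex space form with $\Ric\omega=(n+1)c\,\omega$ has the local potential $c^{-1}\log(1+c|z|^2)$, to be read as $|z|^2$ if $c=0$. Its geodesic ball $\{|z|<r\}$ has volume $\kappa_n\rho^n$, where $\rho=r^2/(1+cr^2)$, and perimeter
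\[
A_c(\kappa_n\rho^n):=n\kappa_n\rho^{n-1}\sqrt{2\rho(1-c\rho)}.
\]
Our main result is the following.

\begin{theorem}\label{th:main}
Assume that $\Ric\omega\geq(n+1)c\,\omega$ for some $c\in\R$. Then the volume of $X$ is at most that of the space form, and
\[
I_X(v)\leq A_c(v),\qquad \forall\ 0<v<\Vol(X).
\]
\end{theorem}

Morgan and Johnson \cite{MJ00} proved the Riemannian version, in which the model has constant sectional curvature. It covers the case $c=0$, but for $c\neq0$ their model is not K\"ahler. Li and Wang \cite{LW05} obtained volume comparison with complex space forms under a lower bound on the bisectional curvature. Under a Ricci bound alone, Liu \cite{Liu11} showed that the corresponding Laplacian comparison is false, and he proved volume comparison for small balls of real analytic metrics. Sharp results are also known at the largest scale. For $c<0$ there is Munteanu's bound for the bottom of the spectrum \cite{Mun09}. For $c>0$ there is the inequality
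\begin{equation}\label{eq:fujita}
\Vol(X)\leq\kappa_nc^{-n},
\end{equation}
due to Fujita \cite{Fuj18} for K\"ahler--Einstein metrics and to Zhang \cite{Zha22} in general (see \cite{BB17} for manifolds with symmetries). This is the first assertion of Theorem~\ref{th:main}, and we shall recover it on the way. To our knowledge, the comparison at intermediate volumes is new for every $c\neq0$, even for K\"ahler--Einstein metrics.

The bound is attained: small geodesic balls in $\mathbb P^n$ are isoperimetric (see \cite{Nar09}), so equality holds there for small $v$. For $c<0$, according to the recent preprint \cite{Kal26}, $A_c$ is the isoperimetric profile of the model at all volumes. Neither fact is used below. We do not characterize equality, and we do not treat non-compact manifolds.

In the positive case the regions come from pseudoconvex domains:

\begin{theorem}\label{th:psc}
Assume that $\Ric\omega\geq(n+1)c\,\omega$ with $c>0$. For every $0<v<\Vol(X)$ and $\delta>0$ there is a holomorphic section $f$ of a positive Hermitian line bundle such that $\Omega=\{|f|>1\}$ is a smoothly bounded strongly pseudoconvex open set with
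\[
|\Vol(\Omega)-v|<\delta,\qquad {\rm Area}(\partial\Omega)<A_c(v)+\delta.
\]
\end{theorem}

Let us first describe the idea informally. Suppose that the Bergman kernel of a domain $\Omega\subset\C^n$ with pole at $x$ is constant, hence equal to $1/\Vol(\Omega)$. Shrink $\Omega$ to $x$ through the sublevel sets of its pluricomplex Green function $G$. Hadamard's formula (see section 2 in \cite{Wang14}) expresses the first variation of the kernel through $\int_{\partial\Omega}|\nabla G|^{-1}$, and Berndtsson's theorem bounds this variation from above. If $\int_{\partial\Omega}|\nabla G|$ is also controlled by the volume, the Cauchy--Schwarz inequality bounds the area. Thus we need to \textbf{find domains with constant Bergman kernel} in $X$.

We shall do this approximately, with smooth weights in place of domains. It suffices to find functions $\theta_k:X\to[0,1]$ in $W^{1,1}$ such that
\begin{equation}\label{eq:goal}
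\begin{gathered}
\int\theta_k\,d\mu\to\rho^n,\qquad \int\theta_k(1-\theta_k)\,d\mu\to0,\\
\limsup\Big(\int|\partial\theta_k|\,d\mu\Big)^2\leq n^2\rho^{2n-1}(1-c\rho).
\end{gathered}
\end{equation}
Indeed, by compactness in $BV$, a subsequence then converges in $L^1$ to the characteristic function of a set of volume $\kappa_n\rho^n$. By lower semicontinuity, its perimeter is at most $A_c(\kappa_n\rho^n)$.

The role of the Green function is played by the following envelopes. Fix $x\in X$ and local coordinates $z$ centred at $x$, defined near $\{|z|\leq1\}$. Let $(L,h)$ be a line bundle whose curvature form $\alpha=i\Theta(L,h)$ is smooth and positive. Call $\varphi$ $\alpha$-plurisubharmonic if it is quasi-plurisubharmonic and $\alpha+i\partial\dbar\varphi\geq0$. For $t\geq0$ put
\[
\varphi_t:=\sup\{\varphi\ \text{$\alpha$-plurisubharmonic}:\ \varphi\leq0,\ \varphi\leq t\log|z|^2+O(1)\text{ at }x\},
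\]
with $\varphi_t\equiv-\infty$ if there is no competitor. Thus $\varphi_0=0$ and $\varphi_t$ decreases with $t$. In dimension one the sets $\{\varphi_t<0\}$ form the Hele-Shaw flow with source $x$ (see \cite{RWN15}). We call
\[
q:=\sup\{t\geq0:\ \varphi_t=0\}:\ X\to[0,\infty]
\]
the \textbf{arrival time} of $(L,h)$.

\begin{kl}
Let $(L_1,h_1)$ and $(L_2,h_2)$ be positive line bundles on $X$ with arrival times $q_1$ and $q_2$. For a section $F$ of $K_X+L_1+L_2$, denote by $|F|^2$ the measure $i^{n^2}F\wedge\bar F\,h_1h_2$. Assume that $F$ is holomorphic, that $F(x)\neq0$, and that $F$ has least norm among holomorphic sections with the same value at $x$. Then
\[
\int_X(q_1+q_2)|F|^2\leq n\int_X|F|^2.
\]
\end{kl}

We shall apply it with $L_2=-K_X$ and with a metric $h_1$ that \textbf{depends on the extremal section itself}. The term with $q_1$ will play the role of Hadamard's boundary integral, and the term with $q_2$ will produce the factor $1-c\rho$.

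\section{Volumes of Hele-Shaw sets}

Let $(L,h)$, $\alpha$, $\varphi_t$ and $q$ be as above. Adding a local potential of $\alpha$ and applying the Schwarz lemma to each competitor, we get
\begin{equation}\label{eq:schwarz}
\varphi_t\leq t\log|z|^2+C\qquad\text{on }\{|z|<1\},
\end{equation}
with $C$ independent of $t$. Hence, unless $\varphi_t\equiv-\infty$, its upper regularization is a competitor, and $\varphi_t$ is $\alpha$-plurisubharmonic. In particular the sets $\{\varphi_t=0\}$ are closed and $q$ is a Borel function.

The next lemma combines the dimension count used in \cite{Fuj18} with the standard estimate of Bergman functions by envelopes (cf.\ \cite{Ber09}).

\begin{lemma}\label{le:mass}
Put $\nu=(\alpha/2\pi)^n$. Then $\nu\{q<t\}\leq t^n$ for every $t>0$.
\end{lemma}

\begin{proof}
Give $H^0(X,kL)$ the $L^2$-norm defined by $h^k$ and $\nu$. Let $M_k$ be the maximum of its Bergman function. By Tian's theorem \cite{Tian90}, this function is $(1+o(1))k^n/n!$ uniformly on $X$. The subspace $H_k$ of sections vanishing to order at least $kt$ at $x$ therefore satisfies
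\[
\dim H_k\geq\big(\nu(X)-t^n-o(1)\big)k^n/n!.
\]
If $G\in H_k$ has norm one, then $k^{-1}\log(|G|^2/M_k)$ is a competitor for $\varphi_t$. So the Bergman function of $H_k$ is at most $M_ke^{k\varphi_t}$, and $\dim H_k\leq M_k\int e^{k\varphi_t}d\nu$. Letting $k\to\infty$ gives $\nu\{\varphi_t=0\}\geq\nu(X)-t^n$. Since $\{q<t\}\subset\{\varphi_t<0\}$, the lemma follows.
\end{proof}

\begin{lemma}\label{le:moments}
Let $\sigma$ be a positive measure of mass $r^n$, and let $p\geq0$ be a measurable function with $\sigma\{p<t\}\leq t^n$ for all $t>0$. Then
\[
\int p\,d\sigma\geq\frac n{n+1}r^{n+1},\qquad \int p^{1-n}d\sigma\leq nr.
\]
\end{lemma}

\begin{proof}
The increasing rearrangement $p^*$ of $p$ on $(0,r^n)$ satisfies $p^*(m)\geq m^{1/n}$. Integrate $p^*$ and $(p^*)^{1-n}$.
\end{proof}

\section{Variation of Bergman kernels}

This section contains the proofs of the Key Lemma, of Theorem~\ref{th:main} for $c>0$, and of Theorem~\ref{th:psc}.

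\subsection{The first variation}

We shall use the following form of Berndtsson's theorem. It is Theorem 1.2 in \cite{Bern09} for smooth weights and follows from Theorem 0.1 in \cite{BP08} in general.

\begin{theorem}\label{th:bern}
Let $(L,h)$ be a smooth Hermitian line bundle on a projective manifold $X$, with curvature form $\alpha$. Let $\Psi$ be a locally bounded $\alpha$-plurisubharmonic function on $\C\times X$ such that $\zeta\mapsto\Psi(\zeta,\cdot)$ is continuous in the supremum norm. Let $K^\zeta(x)$ be the Bergman kernel at $(x,x)$, in a fixed frame, of $H^0(X,K_X+L)$ with the metric $he^{-\Psi(\zeta,\cdot)}$. Then $\log K^\zeta(x)$ is subharmonic in $\zeta$, or identically $-\infty$.
\end{theorem}

The weights below are those of Ross and Witt Nystr\"om \cite{RWN14}. Bounding the initial slope by the slope at infinity is the method of Berndtsson and Lempert \cite{BL16}.

\begin{proof}[Proof of Key Lemma]
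Denote by $\varphi_{j,t}$ the envelopes of $(L_j,h_j)$. Fix a finite set $S\subset[0,\infty)$ containing $0$, and put
\[
\Psi_{j,s}:=\max_{t\in S}(\varphi_{j,t}+ts),\qquad q_j^S:=\max\{t\in S:\varphi_{j,t}=0\}.
\]
Then $\Psi_{j,s}\geq0$, $\Psi_{j,0}=0$ and $\Psi_{j,s}\geq sq_j^S$. Let
\[
m(s):=\min\Big\{\int_X|G|^2e^{-\Psi_{1,s}-\Psi_{2,s}}:\ G\text{ holomorphic},\ G(x)=F(x)\Big\}.
\]
Up to a constant factor, $1/m(s)$ is the Bergman kernel at $x$. Theorem~\ref{th:bern}, with $s=\re\zeta$, shows that $\log m$ is concave on $\R$.

For $s>0$, \eqref{eq:schwarz} gives $\Psi_{j,s}\leq C$ on $\{|z|^2<e^{-s}\}$. By the mean value inequality on this ball, $m(s)\geq C'e^{-ns}$ with $C'>0$. Thus the concave function $\log m(s)+ns$ is bounded below on $(0,\infty)$, and so it is non-decreasing. Since $m(0)=\int|F|^2$, we get
\[
e^{-ns}\int_X|F|^2\leq m(s)\leq\int_Xe^{-s(q_1^S+q_2^S)}|F|^2,\qquad s\geq0.
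\]
The two sides agree at $s=0$. Comparing derivatives there gives $\int(q_1^S+q_2^S)|F|^2\leq n\int|F|^2$. As $S$ increases to the set of non-negative rationals, $q_j^S$ increases to $q_j$, and monotone convergence finishes the proof.
\end{proof}

\subsection{Self-reproducing sections}

In this subsection and the next we assume that $\Ric\omega\geq(n+1)c\,\omega$ with $c>0$. We also assume that $(L,h)$ is a line bundle with curvature form $\ell\omega$, $\ell>0$, which has a holomorphic section not vanishing at $x$. Fix $\rho>0$ with $\rho^n<\mu(X)$.

\begin{lemma}\label{le:section}
There exists $f\in H^0(X,L)$ with $f(x)\neq0$ such that
\begin{equation}\label{eq:reproduce}
\int_X\frac{\langle G,f\rangle_h}{1+|f|_h^2}\,d\mu=\rho^n\,\frac{G(x)}{f(x)},\qquad\forall\ G\in H^0(X,L).
\end{equation}
\end{lemma}

\begin{proof}
On the finite dimensional space $H^0(X,L)$ consider the upper semicontinuous function
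\[
\mathcal F(f):=\rho^n\log|f(x)|_h^2-\int_X\log(1+|f|_h^2)\,d\mu .
\]
Put $\|f\|=\max|f|_h$. Since $\Delta\log|f|_h^2\geq-n\ell$, Green's formula gives $\int\log|f|^2_h\,d\mu\geq\mu(X)\log\|f\|^2-C$. Hence
\[
\mathcal F(f)\leq(\rho^n-\mu(X))\log\|f\|^2+C,
\]
which tends to $-\infty$ as $\|f\|\to\infty$. So $\mathcal F$ attains a finite maximum at some $f$, and $f(x)\neq0$. Differentiating $\mathcal F(f+\zeta G)$ with respect to $\zeta$ at $0$ gives \eqref{eq:reproduce}.
\end{proof}

Fix such an $f$ and put
\[
\theta:=\frac{|f|_h^2}{1+|f|_h^2},\qquad\tau:=1-\theta,\qquad h_1:=\tau h.
\]
Taking $G=f$ in \eqref{eq:reproduce}, we get
\begin{equation}\label{eq:volume}
\int_X\theta\,d\mu=\rho^n.
\end{equation}
Taking $G(x)=0$, we see that $f$ has least norm, with respect to $h_1$ and $\mu$, among sections with the same value at $x$.

Outside the zeros of $f$ we have $i\partial\dbar\log|f|_h^2=-\ell\omega$. So the curvature form of $h_1$ is
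\begin{equation}\label{eq:alpha}
\alpha=\ell\omega+i\partial\dbar\log(1+|f|_h^2)=\ell\tau\omega+\gamma,\qquad\gamma:=\frac{i\partial\theta\wedge\dbar\theta}{\theta\tau}.
\end{equation}
The form $\gamma=\alpha-\ell\tau\omega$ is smooth on $X$, semi-positive and of rank at most one. Hence $\alpha>0$ and
\begin{equation}\label{eq:sigma}
\Big(\frac{\alpha}{2\pi\ell}\Big)^n=\tau^n\mu+\sigma,\qquad
\sigma:=\frac{\tau^{n-1}\tr_\omega\gamma}{\ell}\,\mu=\frac{\tau^{n-2}|\partial\theta|^2}{\ell\theta}\,\mu.
\end{equation}
Since $\alpha$ is cohomologous to $\ell\omega$, we have $\int\alpha^n=\ell^n\int\omega^n$ and $\int\tr_\omega\alpha\,d\mu=n\ell\mu(X)$. These two identities read
\begin{equation}\label{eq:stokes}
\sigma(X)=\int_X(1-\tau^n)\,d\mu,\qquad\int_X\tau^{1-n}d\sigma=n\rho^n.
\end{equation}

\subsection{The area estimate}

\begin{proposition}\label{pr:area}
We have $c\rho\leq1$,
\begin{equation}\label{eq:layer}
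\varepsilon:=\int_X\theta\tau\,d\mu\leq\rho^{n-1}\Big(\frac{(n+1)\rho^n}{\ell}\Big)^{1/(n+1)},
\end{equation}
and
\begin{equation}\label{eq:area}
\Big(\int_X|\partial\theta|\,d\mu\Big)^2\leq n^2\rho^n(1-c\rho)(\rho^n+n\varepsilon)^{(n-1)/n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $L_1=L$ carry the metric $h_1$. Let $L_2=-K_X$ carry the metric defined by $\mu$, whose curvature form is $\Ric\omega$. Then $K_X+L_1+L_2=L$, and the measure attached to $f$ is $\theta\mu$. The Key Lemma gives
\[
\int_X(q_1+q_2)\,\theta\,d\mu\leq n\rho^n.
\]
Since $(\Ric\omega/2\pi)^n\geq(n+1)^nc^n\theta\mu$, Lemma~\ref{le:mass} allows us to apply Lemma~\ref{le:moments} to the measure $\theta\mu$ and the function $q_2/((n+1)c)$. We obtain $\int q_2\theta\,d\mu\geq nc\rho^{n+1}$. Putting $p:=q_1/\ell$, we conclude that
\begin{equation}\label{eq:hadamard}
0\leq\ell\int_Xp\,\theta\,d\mu\leq n\rho^n(1-c\rho).
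\end{equation}
In particular $c\rho\leq1$.

By Lemma~\ref{le:mass} and \eqref{eq:sigma},
\begin{equation}\label{eq:dist}
(\tau^n\mu+\sigma)\{p<t\}\leq t^n,\qquad\forall\ t>0.
\end{equation}
We first apply Lemma~\ref{le:moments} to $p$ and the measure $\theta\tau^n\mu$. With \eqref{eq:hadamard} this gives
\[
\frac n{n+1}\Big(\int_X\theta\tau^nd\mu\Big)^{(n+1)/n}\leq\frac{n\rho^n}{\ell}.
\]
By H\"older's inequality, $\varepsilon\leq\rho^{n-1}(\int\theta\tau^nd\mu)^{1/n}$, and \eqref{eq:layer} follows.

Next we apply Lemma~\ref{le:moments} to $p$ and $\sigma$. Write $\sigma(X)=r^n$. Since $\theta\leq1-\tau^n\leq\theta+n\theta\tau$, \eqref{eq:stokes} gives $\rho^n\leq r^n\leq\rho^n+n\varepsilon$. By H\"older's inequality and \eqref{eq:stokes},
\begin{align*}
\int_X\frac{|\partial\theta|^2}{\ell p\,\theta}\,d\mu=\int_X\frac{\tau^{2-n}}{p}\,d\sigma
&\leq\Big(\int_X\tau^{1-n}d\sigma\Big)^{\frac{n-2}{n-1}}\Big(\int_Xp^{1-n}d\sigma\Big)^{\frac1{n-1}}\\
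&\leq(nr^n)^{\frac{n-2}{n-1}}(nr)^{\frac1{n-1}}=nr^{n-1}.
\end{align*}
Here the first integral is taken over $\{\partial\theta\neq0\}$, where $0<p<\infty$ almost everywhere by \eqref{eq:dist} and \eqref{eq:hadamard}. Multiplying by \eqref{eq:hadamard} and using the Cauchy--Schwarz inequality, we get \eqref{eq:area}.
\end{proof}

\subsection{Positive Ricci curvature}

We now remove the assumption that a multiple of $\omega$ is a curvature form.

\begin{proof}[Proof of Theorem~\ref{th:main} for $c>0$]
Since $X$ is Fano, $H^2(X,\mathcal O)=0$. So the Chern classes of holomorphic line bundles form a full lattice in $H^{1,1}(X,\R)$. For each integer $\ell$ choose a line bundle $L^{(\ell)}$ whose class is at bounded distance from $\ell[\omega/2\pi]$. By the $\partial\dbar$-lemma it has a metric with curvature form $\ell\omega_\ell$, where $\omega_\ell\to\omega$ in $C^\infty$. For large $\ell$ the form $\omega_\ell$ is K\"ahler, and $\Ric\omega_\ell\geq(n+1)c_\ell\,\omega_\ell$ with $0<c_\ell\to c$. As the curvature of $L^{(\ell)}$ is at least $\ell\omega/2$, H\"ormander's $L^2$-estimate provides, for large $\ell$, a section not vanishing at $x$.

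Fix $\rho$ with $0<\rho^n<\mu(X)$. For large $\ell$ we may apply Lemma~\ref{le:section} and Proposition~\ref{pr:area} to $\omega_\ell$ and $L^{(\ell)}$. Denote the resulting sections and functions by $f_\ell$ and $\theta_\ell$. In the limit we get $c\rho\leq1$, which proves \eqref{eq:fujita}. By \eqref{eq:volume}, \eqref{eq:layer} and \eqref{eq:area}, the functions $\theta_\ell$ satisfy \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:psc}]
Take $\theta_\ell$ as above with $\kappa_n\rho^n=v$, and fix $0<\eta<1/2$. By the coarea formula and Sard's theorem, $\theta_\ell$ has a regular value $b_\ell\in(\eta,1-\eta)$ such that
\[
{\rm Area}\{\theta_\ell=b_\ell\}\leq\frac{A_c(v)+o(1)}{1-2\eta}.
\]
The characteristic function of $\{\theta_\ell>b_\ell\}$ differs from $\theta_\ell$ by at most $\theta_\ell(1-\theta_\ell)/\eta$. Hence the volume of this set tends to $v$. It is a regular sublevel set of the strictly plurisubharmonic function $-\log|f_\ell|^2$. It remains to take $\eta$ small and $\ell$ large, and to multiply $f_\ell$ by a constant.
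\end{proof}

\section{Variation of torsion functions}

It remains to prove Theorem~\ref{th:main} for $c\leq0$. The case $c=0$ follows by letting $c\uparrow0$. So after scaling we may assume that
\[
\Ric\omega\geq-(n+1)\omega.
\]
We shall derive a differential inequality for the largest torsional rigidity at given volume, in the spirit of the inequality of Bavard and Pansu \cite{BaP86} for the isoperimetric profile.

\subsection{Level sets}

The K\"ahler condition enters only in the next lemma. Its proof combines a $P$-function, as in \cite{Wei71}, with an integration by parts for the complex Hessian of the kind used in \cite{Mun09} and \cite{WangXD17}.

\begin{lemma}\label{le:level}
Let $w\geq0$ be continuous on $X$, and smooth with $\Delta w=-n$ on $\{w>0\}$. Put $N=|\partial w|^2$ and $V(s)=\mu\{w>s\}$. Then $V$ is locally absolutely continuous on $(0,\infty)$, and there is a locally absolutely continuous function $F$ such that, for almost every $s\in(0,\max w)$,
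\[
F\leq nV\max_{\{w=s\}}N,\qquad (nV)^2\leq|V'|F,\qquad F'\leq F-n(n+1)V.
\]
\end{lemma}

\begin{proof}
The critical set of $w$ in $\{w>0\}$ has measure zero, since $\Delta w\neq0$. So the coarea formula gives $d\mu=d\nu_s\,ds$ there, with $\nu_s$ carried by $\{w=s\}$. It follows that $V$ and
\[
F(s):=\int_{\{w>s\}}\big(nN-\re\langle\partial N,\partial w\rangle\big)\,d\mu
\]
are locally absolutely continuous. By the divergence theorem, for almost every $s$,
\[
|V'|=\int d\nu_s,\qquad nV=\int N\,d\nu_s,\qquad F=\int N^2d\nu_s.
\]
The first two inequalities follow. Moreover
\begin{equation}\label{eq:Fprime}
F'=-n^2V+\int\re\langle\partial N,\partial w\rangle\,d\nu_s.
\end{equation}

We now use covariant derivatives in a unitary frame and sum over repeated indices. The tensor $B_{j\bar k}:=w_{j\bar k}+g_{j\bar k}$ is trace free. Bochner's formula and direct differentiation give
\begin{align*}
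\Delta N&\geq|w_{jk}|^2+|B|^2+n-(n+1)N,\\
\langle\partial N,\partial w\rangle&=w_{jk}w_{\bar j}w_{\bar k}+B_{j\bar k}w_{\bar j}w_k-N.
\end{align*}
Hence $P:=(N-1)e^{-w}$ satisfies
\begin{align*}
e^w\Delta P&=\Delta N-2\re\langle\partial N,\partial w\rangle+(N-1)(N+n)\\
&\geq|w_{jk}-w_jw_k|^2+|B|^2-2B_{j\bar k}w_{\bar j}w_k.
\end{align*}
Since $\omega$ is K\"ahler, $B_{j\bar k,\bar j}=(\Delta w)_{\bar k}=0$. So for a regular value $s$, integration by parts gives
\begin{align*}
-\int_{\{w>s\}}e^{-w}B_{j\bar k}w_{\bar j}w_k\,d\mu&=\int_{\{w>s\}}(e^{-w}-e^{-s})_{\bar j}B_{j\bar k}w_k\,d\mu\\
&=\int_{\{w>s\}}(e^{-s}-e^{-w})|B|^2d\mu\geq0.
\end{align*}
Therefore
\[
0\leq\int_{\{w>s\}}\Delta P\,d\mu=e^{-s}\int\big(N^2-N-\re\langle\partial N,\partial w\rangle\big)\,d\nu_s.
\]
Thus the integral in \eqref{eq:Fprime} is at most $F-nV$, which is the third inequality.
\end{proof}

\subsection{The torsion profile}

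From now on volumes are measured by $\mu$. For $w\in H^1(X)$ and $0\leq v<\mu(X)$ put
\begin{gather*}
\mathcal J(w):=\int_X\Big(2w-\frac{|\partial w|^2}n\Big)d\mu,\\
T(v):=\sup\{\mathcal J(w):\ w\geq0,\ \mu\{w>0\}\leq v\}.
\end{gather*}
Functions vanishing on a set of measure at least $\mu(X)-v$ satisfy a uniform Poincar\'e inequality. So the supremum is finite, and it is attained by weak compactness. Testing with $((1-o(1))\rho-|z|^2)_+$, in coordinates that are unitary at the origin, we get
\begin{equation}\label{eq:small}
T(\rho^n)\geq(1-o(1))\frac{\rho^{n+1}}{n+1},\qquad\rho\to0.
\end{equation}
Define $\Lambda_0$ by $\Lambda_0(\rho^n)=\rho/(1+\rho)$.

\begin{proposition}\label{pr:torsion}
For $0<v_1<v_2<\mu(X)$ we have
\[
T(v_2)-T(v_1)\geq\frac1n\int_{v_1}^{v_2}\Lambda_0(v)\,dv.
\]
\end{proposition}

\begin{proof}
Suppose not. Put $\Lambda=a\Lambda_0$ and $\Phi(v)=\frac1n\int_0^v\Lambda$, where $0<a<1$ is so close to $1$ that $(T-\Phi)(v_2)<(T-\Phi)(v_1)$. Note that
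\begin{equation}\label{eq:ode}
nv\Lambda'(v)=\Lambda(v)\big(1-\Lambda(v)/a\big).
\end{equation}
Put
\[
M:=\sup\big\{\mathcal J(w)-\Phi(\mu\{w>0\}):\ w\geq0,\ \mu\{w>0\}\leq v_2\big\}.
\]
Then $M\geq(T-\Phi)(v)$ for all $v\leq v_2$. Thus $M>(T-\Phi)(v_2)$. Also $M>0$, by \eqref{eq:small} and $a<1$. So every maximizer has $0<\mu\{w>0\}<v_2$. This is a free boundary problem of Alt--Caffarelli type \cite{AC81}. We only need a gradient bound for one maximizer, and we shall obtain it by Modica's method \cite{Mod85}.

\medskip
\emph{Step 1: approximation.} Let $b:\R\to[0,1]$ be smooth and non-decreasing, with $b=0$ on $(-\infty,0]$ and $b=1$ on $[1,\infty)$. For $0<\varepsilon<1$ put $V_\varepsilon(w)=\int b(w/\varepsilon)\,d\mu$, so that
\[
\mu\{w>\varepsilon\}\leq V_\varepsilon(w)\leq\mu\{w>0\}.
\]
We maximize $\mathcal J-\Phi\circ V_\varepsilon$ over $\{w\in H^1(X):V_\varepsilon(w)\leq v_2\}$. Replacing $w$ by $w_+$ does not decrease this functional. By the Poincar\'e inequality for $(w-\varepsilon)_+$, there are maximizers $w_\varepsilon\geq0$, bounded in $H^1$ uniformly in $\varepsilon$. The maximum is at least $M$.

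Along a sequence $\varepsilon\to0$, $w_\varepsilon$ converges weakly in $H^1$ and almost everywhere to some $w$, and $V_\varepsilon(w_\varepsilon)$ converges to some $v_0$. Then $\mu\{w>0\}\leq v_0$ by Fatou's lemma, and $\mathcal J(w)-\Phi(v_0)\geq M$. As $\Phi$ is strictly increasing, $w$ attains $M$ and $\mu\{w>0\}=v_0\in(0,v_2)$. In particular, the constraint on $w_\varepsilon$ is inactive for small $\varepsilon$. Hence $w_\varepsilon$ is a smooth solution of
\[
2\Delta w_\varepsilon=U'(w_\varepsilon),\qquad U(s):=\lambda_\varepsilon b(s/\varepsilon)-2ns,
\]
where $\lambda_\varepsilon:=\Lambda(V_\varepsilon(w_\varepsilon))$ tends to $\lambda:=\Lambda(v_0)>0$.

\medskip
\emph{Step 2: the gradient bound.} Since $\Delta w_\varepsilon\geq-n$, Green's formula gives $w_\varepsilon\leq R$ with $R$ independent of $\varepsilon$. Choose a quadratic polynomial $k$ with $k(0)=0$, $k''=-(n+1)$ and $k'>2n$ on $[0,R]$. Consider a maximum point of
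\[
Q:=\tfrac12|\nabla w_\varepsilon|^2-U(w_\varepsilon)-k(w_\varepsilon).
\]
If $\nabla w_\varepsilon\neq0$ there, then $U'+k'$ is an eigenvalue of the real Hessian of $w_\varepsilon$. Since $U'\geq-2n$, the Riemannian Bochner formula gives
\begin{align*}
0\geq2\Delta Q&\geq(U'+k')^2-(U'+k')U'-(k''+n+1)|\nabla w_\varepsilon|^2\\
&=(U'+k')k'>0,
\end{align*}
which is absurd. So $\nabla w_\varepsilon=0$ at that point, and there $Q\leq2nw_\varepsilon-k(w_\varepsilon)\leq0$. Hence $|\partial w_\varepsilon|^2\leq\lambda_\varepsilon+k(w_\varepsilon)$ on $X$. It follows that $w_\varepsilon\to w$ uniformly, and that
\begin{equation}\label{eq:grad}
\Delta w=-n,\qquad|\partial w|^2\leq\lambda+k(w)\qquad\text{on }\{w>0\}.
\end{equation}

\medskip
\emph{Step 3: comparison with truncations.} Let $V$ and $F$ be as in Lemma~\ref{le:level}. As $s\to0$ we have $V(s)\to v_0$, and $F(s)\leq nv_0\lambda+o(1)$ by \eqref{eq:grad}. Integrating the third inequality of the lemma, we get
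\begin{equation}\label{eq:upper}
F(s)\leq nv_0\big(\lambda+(\lambda-n-1)s\big)+o(s).
\end{equation}
The equation for $w$ gives $\mathcal J((w-s)_+)=\int(w-s)_+\,d\mu=\int_s^\infty V$ for all $s\geq0$. Since $w$ attains $M$, the second inequality of the lemma yields, for small $s$,
\begin{equation}\label{eq:compare}
\int_0^sV\geq\Phi(v_0)-\Phi(V(s))=\int_0^s\frac{\Lambda(V)|V'|}{n}\geq\int_0^sV\,\frac{nV\Lambda(V)}{F}.
\end{equation}
The first inequality in \eqref{eq:compare} gives $V(s)\geq v_0-nv_0s/\lambda-o(s)$. As $v\Lambda(v)$ is increasing, \eqref{eq:ode} then implies
\begin{equation}\label{eq:lower}
nV(s)\Lambda(V(s))\geq nv_0\big(\lambda+(\lambda/a-n-1)s\big)-o(s).
\end{equation}
Because $a<1$, \eqref{eq:upper} and \eqref{eq:lower} show that $nV\Lambda(V)>F$ for all small $s>0$. This contradicts \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} for $c=-1$]
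Fix $0<v=\rho^n<\mu(X)$, and let $w$ attain $T(v)$. By Proposition~\ref{pr:torsion}, $T$ is strictly increasing, so $\mu\{w>0\}=v$. For $s>0$ put $w_s=\min(w,s)$ and $V(s)=\mu\{w>s\}$. The functions $w+tw_s$, $|t|<1$, are competitors for $T(v)$. Differentiating at $t=0$, we get
\[
\int_X|\partial w_s|^2d\mu=n\int_Xw_s\,d\mu\leq nsv.
\]
Consequently
\[
T(v)-T(V(s))\leq\mathcal J(w)-\mathcal J((w-s)_+)=\mathcal J(w_s)\leq sv.
\]
Since $V(s)\to v$ as $s\to0$, Proposition~\ref{pr:torsion} gives
\[
v-V(s)\leq(1+o(1))\,nsv/\Lambda_0(v).
\]
The functions $\theta_s:=w_s/s$ increase to the characteristic function of $\{w>0\}$ as $s\downarrow0$. Their gradients vanish almost everywhere outside $\{0<w\leq s\}$. By the Cauchy--Schwarz inequality,
\[
\Big(\int_X|\partial\theta_s|\,d\mu\Big)^2\leq\frac{nv}{s}\,(v-V(s))\leq(1+o(1))\,n^2\rho^{2n-1}(1+\rho).
\]
This is \eqref{eq:goal} with $c=-1$.
\end{proof}

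\end{document}
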